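# On the laws of virtually nilpotent linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the laws of a linear group need not have a finite basis. The example is an explicit subgroup of $\mathrm{GL}_4(\mathbb Z)$, an extension of the five-dimensional integral Heisenberg group by a group of order $16$. It answers negatively the finite basis problem for linear groups, for polycyclic groups and for virtually nilpotent groups. We also give a virtually nilpotent subgroup of $\mathrm{GL}_5(\mathbb Z)$ whose variety has $2^{\aleph_0}$ subvarieties.

The proofs use weight decompositions and cross-effects, which also appear in the work of Djament and Touzé on generic representations, and a congruence for determinants modulo $2$.

**MSC:** 20E10; 20F18, 20F19, 20H20.

**Keywords:** varieties of groups, finite basis problem, polycyclic groups, weight decompositions.

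## Introduction

### Laws of groups

A *law* of a group $G$ is a word that takes the value $1$ under every substitution of elements of $G$ for its variables. The groups satisfying all the laws of $G$ form the *variety* $\operatorname{var}(G)$. The group $G$ is *finitely based* if finitely many of its laws imply all the others.

B. H. Neumann [Ne37] asked whether every group is finitely based. Olshanskii [Ol70], Adian [Ad70] and Vaughan-Lee [VL70a] showed that this is not so. The problem then became to decide it for the natural classes of groups; see the surveys [BO91, GK03].

The free groups of $\operatorname{var}(G)$ define a functor on free groups of finite rank, and a finite basis amounts to a finite presentation of that functor. In the additive setting, Djament and Touzé proved that a finitely generated functor on free abelian groups of finite rank, with finitely generated abelian groups as values, is noetherian and finitely presented [DT, Theorems 3 and 10]. This suggests a positive answer for virtually nilpotent groups, whose relatively free groups of finite rank are again virtually nilpotent. We reach the opposite conclusion.

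### The finite basis property

**Case of nilpotent groups and of finite groups.** The two classical results are the following.

**Theorem 1** (Lyndon [Ly52], Oates–Powell [OP64]). *Every nilpotent group and every finite group is finitely based.*

**Case of connected linear groups.** A linear group with a nontrivial law is virtually solvable [Pl67], so it has a triangularizable subgroup of finite index. The strongest general result known to us about such groups is this one.

**Theorem 2** (Krasil'nikov [Kr90]). *Every group with nilpotent derived subgroup is finitely based.*

Hence Zariski-connected linear groups and supersolvable groups are finitely based. Moreover, every linear group and every polycyclic group has a finitely based subgroup of finite index. To our knowledge it has remained open whether these groups are themselves finitely based, even when they are virtually nilpotent.

**Case of virtually nilpotent groups.** Let $D\subset\mathrm{GL}_2(\mathbb Z)$ be the dihedral group of the eight signed permutation matrices. Put

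$$
G=\left\{\begin{pmatrix}\pm1&*&*\\0&d&*\\0&0&1\end{pmatrix}\;\middle|\; d\in D\right\}\subset\mathrm{GL}_4(\mathbb Z),
$$

where the diagonal blocks have sizes $1,2,1$ and the stars are arbitrary integer blocks. This group is polycyclic of Hirsch length $5$, and it has a subgroup of index $16$ that is nilpotent of class $2$. Consider the words

$$
\kappa=[X_1,X_2,X_3],\qquad w_m=\big[\kappa^{\,Y_1^2\cdots Y_m^2},\,\kappa\big].
$$

**Theorem 3** (Theorem 5.1). *All the $w_m$ are laws of $G$. For every $N\ge1$, the law $w_{N+2}$ is not a consequence of the laws of $G$ in at most $N$ variables. In particular, $G$ is not finitely based.*

The group $G$ has a subgroup of index $2$ to which Theorem 2 applies. So that theorem does not extend even to overgroups of index $2$.

**Corollary 4** (Corollary 5.2). *Each of the following classes contains a group that is not finitely based:*

1. *polycyclic subgroups of $\mathrm{GL}_4(\mathbb Z)$;*
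2. *finitely generated torsion-free virtually nilpotent groups;*
3. *real Lie groups with finitely many components and nilpotent identity component.*

### Subvarieties

The variety of a finite group has finitely many subvarieties [OP64]. By Theorem 2, the variety of a nilpotent-by-abelian group has at most countably many. Consider now

$$
\widehat G=\left\{\begin{pmatrix}d&*&*\\0&1&*\\0&0&d'\end{pmatrix}\;\middle|\; d,d'\in D\right\}\subset\mathrm{GL}_5(\mathbb Z),
$$

with diagonal blocks of sizes $2,1,2$. It is again polycyclic and virtually nilpotent of class $2$.

**Theorem 5** (Theorem 5.4). *The variety $\operatorname{var}(\widehat G)$ has $2^{\aleph_0}$ subvarieties.*

### Complements

Theorem 3 holds for every variety that contains $G$ and satisfies the laws $w_m$. The groups that witness it can be taken to be finite $2$-groups (Remark 5.3).

Two cases are not decided here: virtually abelian groups, and linear groups in positive characteristic. Our construction needs a non-abelian torsion-free nilpotent normal subgroup.

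### Methods

**Weights and the characteristic ring.** In [DT, Chapters 3, 6 and 7], a functor is studied through the weights of a commutative action on it and on its cross-effects. These weights are recorded in a quotient of a monoid algebra, the *characteristic algebra*.

Similar objects appear here for the central subgroup $E=M_n(\mathbb F_2)$ of a finite Heisenberg group. Over $\mathbb Q$, a weight decomposition shows that certain semidirect products lie in $\operatorname{var}(G)$ whenever their weights are characters of rank at most one (Proposition 2.5). These characters define an integral characteristic ring $C$.

**The determinant modulo 2.** Decompositions valid over a field can fail over $\mathbb Z$; an example is given in [DT, §11.3.1]. Here that failure is the source of the counterexample. The determinant $E\to\mathbb F_2$ vanishes on all matrices of small rank, and yet it factors through $C$ (Lemma 2.3).

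We use it as a commutator form to build groups $H_n$. They violate $w_n$, although their subgroups on $n-2$ generators lie in $\operatorname{var}(G)$. The top cross-effect of the determinant gives the independent laws needed for Theorem 5. No theorem of [DT] is used in the proofs.

**Earlier ideas.** Laws involving a long product of squares go back to Bryant [Br73] and Kleiman [Kl73]. Bryant also found a finite group with a distinguished element whose laws are not finitely based [Br82]. Identities that bracket an element with one of its own transforms, in characteristic $2$, appear in Vaughan-Lee's work on Lie algebras [VL70b].

The closest group varieties we know are those of Gupta–Krasil'nikov [GK99] and Krasil'nikov [Kr09]. The new point is that our test groups lie locally in the variety of one fixed linear group.

### Organization of the paper

Section 1 fixes notation. Section 2 treats weights and the characteristic ring. Section 3 constructs the groups $H_n$, and Section 4 places them, globally or locally, in our two varieties. Section 5 deduces the theorems.

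## 1. Conventions, notation and reminders

**Convention.** We write $a^b=b^{-1}ab$, $[a,b]=a^{-1}a^b$ and $[a,b,c]=[[a,b],c]$. The subgroup of a group $P$ generated by its squares is $P^2$. A *sign character* is a homomorphism to $\{\pm1\}$.

If $P$ is finite, a rational representation of $P$ that is trivial on $P^2$ is a sum of sign characters. A variety is closed under subgroups, quotients and products, and a group belongs to it as soon as its finitely generated subgroups do.

### 1.1. The groups $G$ and $\widehat G$

Let $G_{\mathbb Q}$, $G_{\mathbb R}$ and $\widehat G_{\mathbb Q}$ be the groups obtained by allowing rational or real entries in the starred blocks.

**Lemma 1.1.** *We have $G_{\mathbb Q}\in\operatorname{var}(G)$ and $\widehat G_{\mathbb Q}\in\operatorname{var}(\widehat G)$.*

*Proof.* Conjugation by the block scalar matrix $\operatorname{diag}(k,1,k^{-1})$ multiplies the starred blocks by $k$, $k$ and $k^2$. For a suitable integer $k$, it carries any given finite set of elements into the integral group. ∎

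**Lemma 1.2.** *The group $G_{\mathbb R}$, and hence $G$, satisfies every law $w_m$.*

*Proof.* Let $R$ be the subgroup of block unitriangular matrices, and let $Z$ be its upper right corner, which is central in $R$. The quotient $G_{\mathbb R}/R\cong\{\pm1\}\times D$ has class $2$. So every value $u$ of $\kappa$ lies in $R$.

Every product $h$ of squares is congruent modulo $R$ to $\operatorname{diag}(1,\pm I_2,1)$. It therefore acts on $R/Z$ by $\pm1$. Hence $u^h\in u^{\pm1}Z$, and $u^h$ commutes with $u$. ∎

### 1.2. A finite Heisenberg group

**Convention.** From now on, $n\ge3$ is an integer and $E$ is the additive group $M_n(\mathbb F_2)$. Vectors are columns.

Let $\Gamma=\mathbb F_2^n\times\mathbb F_2^n\times E$, with product

$$
(p,q,x)(p',q',x')=(p+p',\;q+q',\;x+x'+p\,q'^{\,T}).
$$

The subgroup $E$ is central, $\Gamma/E$ is elementary abelian, and $(p,q,x)^2=pq^T\in E$. Thus squares are matrices of rank at most $1$, and $\Gamma^2=E$.

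**Lemma 1.3.** *If $P\le\Gamma$ is generated by $N$ elements, then every matrix in $P^2$ has rank at most $N$.*

*Proof.* The first coordinates of the elements of $P$ form a subspace of dimension at most $N$. This subspace contains the columns of every matrix in $P^2$. ∎

Put $A=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ and $B=\begin{pmatrix}1&0\\0&-1\end{pmatrix}$. For $a,b\in\mathbb F_2^n$, define

$$
\chi_{a,b}(x)=(-1)^{a^Txb},\qquad
\rho_{a,b}(p,q,x)=\chi_{a,b}(x)\,B^{\,q^Tb}A^{\,a^Tp}.
$$

Since $AB=-BA$, each $\rho_{a,b}$ is a homomorphism $\Gamma\to D$. On $E$ it is the scalar character $\chi_{a,b}$. These homomorphisms separate the points of $\Gamma$, so

$$
\Gamma\in\operatorname{var}(D)\subset\operatorname{var}(G)\cap\operatorname{var}(\widehat G).\tag{1}
$$

## 2. Weights and the characteristic ring

This section gives two opposite properties of the characters $\chi_{a,b}$. Modulo $2$, they control functions that vanish on all matrices of small rank. Over $\mathbb Q$, they only produce groups in our two varieties.

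### 2.1. Definitions

**Definition 2.1.** Let $E_0$ be a subgroup of $E$. A *weight* of $E_0$ is a sign character of $E_0$. It is *admissible* if it is the restriction of some $\chi_{a,b}$.

The *characteristic ideal* $I(E_0)\subset\mathbb Z[E_0]$ is the intersection of the kernels of the ring homomorphisms defined by the admissible weights. The *characteristic ring* is $C(E_0)=\mathbb Z[E_0]/I(E_0)$.

We write $I=I(E)$ and $C=C(E)$. The basis element of $\mathbb Z[E]$ given by $x\in E$, and its class in $C$, are denoted $[x]$.

The following facts are immediate:

- $I(E_0)=I\cap\mathbb Z[E_0]$;
- $C(E_0)$ is torsion-free as an abelian group;
- $C(E_0)\otimes\mathbb Q$ is a product of copies of $\mathbb Q$, one for each admissible weight;
- the augmentation $\chi_{0,0}$ induces a ring homomorphism $\varepsilon:C\to\mathbb Z$.

### 2.2. Reduction modulo 2

**Definition 2.2.** A function $E\to\mathbb F_2$ is *admissible* if its additive extension to $\mathbb Z[E]$ vanishes on $I$.

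Admissible functions form a vector space. It is stable under translations, because $I$ is an ideal.

**Lemma 2.3.** *Every minor, viewed as a function $E\to\mathbb F_2$, is admissible.*

*Proof.* Fix $k$ rows and $k$ columns, and let $\bar x$ be the corresponding submatrix of $x$. Let $a$ range over the vectors supported on these rows, and $b$ over those supported on these columns. Summing first over $a$ gives

$$
2^{-k}\sum_{a,b}\chi_{a,b}(x)=|\ker\bar x|.
$$

The left side shows that the additive extension of this function vanishes on $I$. The right side is an integer, and it is odd exactly when $\det\bar x=1$. ∎

**Lemma 2.4.** *Let $\mu$ be an admissible function with $\mu(0)=0$. If $\sum_{j=1}^k\epsilon_j[x_j]\in I$, with $\epsilon_j=\pm1$, then*

$$
\sum_{j<l}\mu(x_j+x_l)=0.
$$

*Proof.* Call the given element $i$. Its augmentation is zero, so $k$ is even. Since $2x=0$ in $E$, we have $i^2=2i'$, where

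$$
i'=\tfrac k2\,[0]+\sum_{j<l}\epsilon_j\epsilon_l\,[x_j+x_l]\in\mathbb Z[E].
$$

As $C$ is torsion-free, $i'\in I$. Apply $\mu$ to $i'$. ∎

### 2.3. Weight decompositions over $\mathbb Q$

Let $P\le\Gamma$, and let $V$ be a finite-dimensional rational representation of $P$. Since $P^2$ is central and elementary abelian, $V$ is the direct sum of its weight spaces $V_\chi$ under $P^2$, and each of them is $P$-stable.

Define two groups,

$$
T(V)=V\times\big(V\otimes_{\mathbb Q[P^2]}V\big),\qquad
\widehat T(V)=V\times\big(V\otimes_{\mathbb Q}V\big),
$$

both with product

$$
(v,t)(v',t')=(v+v',\;t+t'+v\otimes v').
$$

The commutator of these two elements is $(0,\,v\otimes v'-v'\otimes v)$. The group $P$ acts diagonally on both groups. The subgroup $P^2$ acts trivially on $V\otimes_{\mathbb Q[P^2]}V$, because its elements have order at most $2$.

**Proposition 2.5.** *If all the weights of $P^2$ on $V$ are admissible, then*

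$$
T(V)\rtimes P\in\operatorname{var}(G),\qquad \widehat T(V)\rtimes P\in\operatorname{var}(\widehat G).
$$

*Proof.* Let $\chi$ be a weight of $V$. Choose $a,b$ such that $\chi_{a,b}$ restricts to $\chi$, and let $W=\mathbb Q^2$ with the action $\rho_{a,b}$.

Then $P^2$ acts trivially on $\operatorname{Hom}(W,V_\chi)$, which is thus a sum of sign characters. The evaluation map $\operatorname{Hom}(W,V_\chi)\otimes W\to V_\chi$ is equivariant and surjective. So $V_\chi$ is a direct summand of a sum of twists of $W$ by sign characters. On each twist, $P$ acts through $D$, since $-I_2\in D$.

Replacing $V$ by a representation of which it is a summand only enlarges our two groups. We may therefore assume that $V=\bigoplus_l V_l$, where $V_l=\mathbb Q^2$ and $P$ acts on $V_l$ by a homomorphism $\sigma_l:P\to D$. Write $v_l$ for the components of $v\in V$.

*The group $T(V)$.* Fix $l$. Let $\theta$ be a linear form on $V\otimes_{\mathbb Q[P^2]}V_l$, and $\psi$ a sign character, such that $\theta(\pi t)=\psi(\pi)\theta(t)$ for all $\pi\in P$. Extend $\theta$ by zero on the other summands of $V\otimes_{\mathbb Q[P^2]}V$. Let $\theta_v$ be the row vector representing the form $y\mapsto\theta(v\otimes y)$ on $V_l$.

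The formulas

$$
(v,t)\longmapsto\begin{pmatrix}1&\theta_v&\theta(t)\\0&I_2&v_l\\0&0&1\end{pmatrix},
\qquad
\pi\longmapsto\operatorname{diag}\big(\psi(\pi),\sigma_l(\pi),1\big)
$$

define a homomorphism $T(V)\rtimes P\to G_{\mathbb Q}$. Indeed, the first map is multiplicative because $\theta_v v'_l=\theta(v\otimes v')$. It is equivariant because $\theta_{\pi v}=\psi(\pi)\,\theta_v\,\sigma_l(\pi)^{-1}$.

Each $V\otimes_{\mathbb Q[P^2]}V_l$ is a sum of sign characters. So these homomorphisms, as $l$ and $\theta$ vary, separate the points of $T(V)$. Together with the projection to $P$, they embed $T(V)\rtimes P$ in the product of $P$ and copies of $G_{\mathbb Q}$. Now use (1) and Lemma 1.1.

*The group $\widehat T(V)$.* Identify $V_j\otimes V_l$ with $M_2(\mathbb Q)$ by $y\otimes y'\mapsto yy'^{\,T}$, and let $t_{jl}$ be the corresponding component of $t$. The matrices of $D$ are orthogonal, so the formulas

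$$
(v,t)\longmapsto\begin{pmatrix}I_2&v_j&t_{jl}\\0&1&v_l^{\,T}\\0&0&I_2\end{pmatrix},
\qquad
\pi\longmapsto\operatorname{diag}\big(\sigma_j(\pi),1,\sigma_l(\pi)\big)
$$

define a homomorphism $\widehat T(V)\rtimes P\to\widehat G_{\mathbb Q}$. As $(j,l)$ varies, these homomorphisms separate the points of $\widehat T(V)$. We conclude as before. ∎

## 3. The test groups

We first build a central extension of $C$ whose commutator form is the determinant. We then check that $E$ acts on it, and induce this action to $\Gamma$.

### 3.1. A central extension of the characteristic ring

For $x\in E$, let $x^\circ$ be the first row of $x$. For a row vector $r$, let $\delta_r(x)$ be the determinant of the matrix obtained from $x$ by replacing its first row by $r$.

The function $\delta_r$ is a linear combination of minors of size $n-1$. Hence it is admissible, and it vanishes on the matrices of rank at most $n-2$. It also depends linearly on $r$. Put

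$$
\beta(x,y)=\delta_{x^\circ}(x+y).
$$

For $x,y,h\in E$, we have

$$
\beta(x,y)+\beta(y,x)=\det(x+y),\tag{2}
$$

$$
\beta(x+h,y+h)=\beta(x,y)+\delta_{h^\circ}(x+y),\tag{3}
$$

$$
\beta(x,y)=0\quad\text{if }\operatorname{rk}(x+y)\le n-2.\tag{4}
$$

**Proposition and definition 3.1.** *The function $\beta$ induces a biadditive map $\beta:C\times C\to\mathbb F_2$. We denote by $U$ the group $C\times\mathbb F_2$ with product*

$$
(c,t)(c',t')=\big(c+c',\;t+t'+\beta(c,c')\big),
$$

*and we put $u_x=([x],0)$ and $z=(0,1)$.*

*Proof.* For fixed $x$, the function $\beta(x,\cdot)$ is a translate of $\delta_{x^\circ}$, so it is admissible. By (2) and Lemma 2.3, the function $\beta(\cdot,y)$ is admissible as well. ∎

The element $z$ is central, and (2) gives

$$
[u_x,u_y]=z^{\det(x+y)}.\tag{5}
$$

In particular the $u_x$ generate $U$. By (4) we have $\beta(x,x)=0$, so $u_x^{-1}=(-[x],0)$. Therefore, for signs $\epsilon_j=\pm1$,

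$$
u_{x_1}^{\epsilon_1}\cdots u_{x_k}^{\epsilon_k}
=\Big(\sum_j\epsilon_j[x_j],\ \sum_{j<l}\beta(x_j,x_l)\Big).\tag{6}
$$

**Proposition 3.2.** *There is an action of $E$ on $U$ by automorphisms such that $h\cdot u_x=u_{x+h}$. It fixes $z$.*

*Proof.* Suppose that the word (6) is trivial. Then $\sum_j\epsilon_j[x_j]$ lies in $I$, and the second coordinate is zero.

Replace each $x_j$ by $x_j+h$. The first coordinate remains zero in $C$, since $I$ is an ideal. By (3), the second coordinate changes by

$$
\sum_{j<l}\delta_{h^\circ}(x_j+x_l),
$$

which is zero by Lemma 2.4. So $u_x\mapsto u_{x+h}$ extends to an endomorphism of $U$.

These endomorphisms compose according to the addition of $E$, so they form an action. They fix $z$ by (5). ∎

### 3.2. The groups $H_n$

Choose a set $S$ of representatives of $\Gamma/E$ containing the identity $e$. Let $M=\prod_{s\in S}U_s$ be a direct product of copies of $U$, and let $z_s\in U_s$ be the copy of $z$. For $\gamma=sx$, with $s\in S$ and $x\in E$, let $u_\gamma\in M$ be the element $u_x$ of the factor $U_s$.

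If $\gamma s=s'h$ with $s'\in S$ and $h\in E$, then $u_{sx}\mapsto u_{\gamma sx}$ defines an isomorphism $U_s\to U_{s'}$, by Proposition 3.2. Hence $\Gamma$ acts on $M$ by $\gamma\cdot u_{\gamma'}=u_{\gamma\gamma'}$.

**Definition 3.3.** We put $H_n=M\rtimes\Gamma$.

For $u\in M$, let $c_s\in C$ be the first coordinate of its component in $U_s$, and put

$$
\zeta(u)=\prod_{s\in S}z_s^{\,\varepsilon(c_s)}.
$$

**Lemma 3.4.** *Let $u\in M$, and let $g\in H_n$ have image $h\in E$ in $\Gamma$. Then*

$$
[u^g,u]=\zeta(u)^{\det h}.
$$

*Proof.* Since $M$ has class $2$, we may replace $g$ by $h$. The element $h$ preserves each factor $U_s$. Write $c_s=\sum_x n_x[x]$. By (5), the exponent of $z_s$ in $[u^h,u]$ is

$$
\sum_{x,y}n_xn_y\det(x+y+h)\pmod 2.
$$

The terms indexed by $(x,y)$ and $(y,x)$ cancel when $x\neq y$. The remaining terms add up to $\varepsilon(c_s)\det h$. ∎

For $J\subset\{1,\dots,m\}$, put $Y_J=\prod_{i\in J}Y_i^2$, in increasing order. The following word is the $m$-th cross-effect of $h\mapsto[\kappa^h,\kappa]$, evaluated on squares:

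$$
\widehat w_m=\prod_{J\subset\{1,\dots,m\}}\big[\kappa^{Y_J},\kappa\big].
$$

The factors are taken in any fixed order.

**Proposition 3.5.**

1. *The group $H_n$ does not satisfy $w_n$.*
2. *It satisfies $\widehat w_m$ if and only if $m\ne n$.*

*Proof.* Since $\Gamma$ has class $2$, every value $u$ of $\kappa$ lies in $M$. The image in $\Gamma$ of a value of $Y_i^2$ is a matrix $r_i$ of rank at most $1$. By Lemma 3.4, the words $w_m$ and $\widehat w_m$ take the values

$$
\zeta(u)^{\det(r_1+\dots+r_m)}
\qquad\text{and}\qquad
\zeta(u)^{\Delta},\quad\text{where }\ \Delta=\sum_J\det\Big(\sum_{i\in J}r_i\Big).
$$

If $m<n$, every term of $\Delta$ vanishes for reasons of rank. If $m>n$, then $\Delta$ is an $m$-fold difference of a polynomial of degree $n$, so it vanishes too.

Now let $m=n$. Substitute $Y_i=(e_i,e_i,0)$, where $(e_i)$ is the standard basis of $\mathbb F_2^n$. Then $r_i=e_ie_i^T$, so $\det(r_1+\dots+r_n)=1$ and $\Delta=1$.

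It remains to find a value $u$ of $\kappa$ with $\zeta(u)\ne1$. Substitute $X_1=u_e$, $X_2=\gamma^{-1}$ and $X_3=\gamma'^{-1}$, where $\gamma,\gamma'\in\Gamma$ are linearly independent modulo $E$. This gives

$$
u=u_\gamma^{-1}\,u_e\,u_{\gamma'}^{-1}\,u_{\gamma'\gamma}.
$$

The four indices lie in distinct cosets of $E$. Hence $\zeta(u)$ is a product of four distinct elements $z_s$, and it is nontrivial. ∎

## 4. Position of the test groups in the two varieties

We realize $H_n$, and then its subgroups on few generators, as subquotients of the groups of Proposition 2.5.

### 4.1. The variety of $\widehat G$

**Proposition 4.1.** *The group $H_n$ belongs to $\operatorname{var}(\widehat G)$.*

*Proof.* Consider the lattice

$$
L=\mathbb Z[\Gamma]/I\,\mathbb Z[\Gamma]=\bigoplus_{s\in S}sC,
$$

and put $V=L\otimes\mathbb Q$. The weights of $\Gamma^2=E$ on $V$ are admissible. Let $v_\gamma\in L$ be the class of $\gamma$.

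The set $L\times(L\otimes L)$ is a subgroup of $\widehat T(V)$. For an element $(v,t)$ of it, let $v_s\in C$ and $t_{ss}\in C\otimes C$ be the components in $sC$ and $sC\otimes sC$. The map

$$
(v,t)\longmapsto\big((v_s,\beta(t_{ss}))\big)_{s\in S}
$$

is a homomorphism to $M$, and it sends $(v_\gamma,0)$ to $u_\gamma$.

Let $K$ be the subgroup generated by the elements $(v_\gamma,0)$. It is $\Gamma$-stable. The map $K\to M$ is surjective, and it is equivariant because it is so on generators. Thus $H_n$ is a quotient of $K\rtimes\Gamma\le\widehat T(V)\rtimes\Gamma$, and Proposition 2.5 applies. ∎

### 4.2. The variety of $G$

**Proposition 4.2.** *Every subgroup of $H_n$ generated by at most $n-2$ elements belongs to $\operatorname{var}(G)$.*

*Proof.* Such a subgroup lies in $M\rtimes P$, where $P\le\Gamma$ is generated by at most $n-2$ elements. Put

$$
E_0=P^2,\qquad I_0=I(E_0),\qquad C_0=C(E_0).
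$$

By Lemma 1.3, all the matrices in $E_0$ have rank at most $n-2$.

Let $V=\mathbb Q[\Gamma]/I_0\,\mathbb Q[\Gamma]$, and let $v_\gamma$ be the class of $\gamma$. This is a representation of $P$ whose weights under $E_0$ are admissible. By Proposition 2.5, it suffices to show that $M$ is a $P$-equivariant quotient of a $P$-stable subgroup of $T(V)$.

Let $F$ be the group with generators $f_\gamma$, for $\gamma\in\Gamma$, and the following relations, where $\gamma,\gamma'\in\Gamma$ and $h\in E_0$:

- **(R1)** all commutators are central;
- **(R2)** $[f_{h\gamma},f_{h\gamma'}]=[f_\gamma,f_{\gamma'}]$;
- **(R3)** $[f_{h\gamma},f_\gamma]=1$;
- **(R4)** $\prod_{h\in E_0}f_{h\gamma}^{\,n_h}=1$ whenever $\sum_h n_h[h]\in I_0$.

Since $E_0$ is central in $\Gamma$, the group $P$ acts on $F$ by $\pi\cdot f_\gamma=f_{\pi\gamma}$.

*Step 1: the assignment $f_\gamma\mapsto u_\gamma$ defines an equivariant surjection $F\to M$.*

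Relations (R1) and (R2) follow from (5). For $h,h'\in E_0$ and $x\in E$, formula (4) gives $\beta(x+h,x+h')=0$. So, by (6), every word in the elements $u_{x+h}$, with $x$ fixed and $h\in E_0$, has second coordinate zero. This gives (R3). It also gives (R4), because $I_0\subset I$.

*Step 2: the assignment $f_\gamma\mapsto(v_\gamma,\tfrac12v_\gamma\otimes v_\gamma)$ defines an equivariant homomorphism $\Phi:F\to T(V)$.*

Relation (R1) is clear. Relation (R2) holds because $E_0$ acts trivially on $V\otimes_{\mathbb Q[E_0]}V$.

For $c,c'\in C_0$, we have $cv_\gamma\otimes c'v_\gamma=c'v_\gamma\otimes cv_\gamma$ in this tensor product. Hence

$$
c\longmapsto\big(cv_\gamma,\ \tfrac12\,cv_\gamma\otimes cv_\gamma\big)
$$

is a homomorphism from the additive group $C_0$ to $T(V)$. It sends the class of $[h]$ to the proposed image of $f_{h\gamma}$. This gives (R3) and (R4).

*Step 3: $\Phi$ is injective.*

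Let $\gamma_1,\dots,\gamma_r$ represent $\Gamma/E_0$, and write $f_j=f_{\gamma_j}$ and $v_j=v_{\gamma_j}$. For $c\in C_0$, represented by $\sum_h n_h[h]$, put

$$
f_j^{\,c}=\prod_h f_{h\gamma_j}^{\,n_h}.
$$

By (R3) and (R4), the map $c\mapsto f_j^{\,c}$ is a well-defined homomorphism $C_0\to F$. By (R1), (R2) and the fact that $E_0$ has exponent at most $2$,

$$
[f_j^{\,c},f_l^{\,c'}]=[f_j^{\,cc'},f_l].
$$

It follows that every element of $F$ can be written

$$
f=f_1^{\,c_1}\cdots f_r^{\,c_r}\prod_{j<l}\,[f_j^{\,c_{jl}},f_l],\qquad c_j,\,c_{jl}\in C_0.
$$

Over the ring $C_0\otimes\mathbb Q$, the module $V$ is free on the $v_j$, and $V\otimes_{\mathbb Q[E_0]}V$ is free on the $v_j\otimes v_l$. Moreover $C_0$ embeds in $C_0\otimes\mathbb Q$.

Suppose that $\Phi(f)=1$. The first coordinate of $\Phi(f)$ is $\sum_jc_jv_j$, so all the $c_j$ are zero. The second coordinate is then

$$
\sum_{j<l}c_{jl}\,(v_j\otimes v_l-v_l\otimes v_j),
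$$

so all the $c_{jl}$ are zero. Hence $f=1$.

Thus $M\rtimes P$ is a quotient of $F\rtimes P$, which embeds in $T(V)\rtimes P\in\operatorname{var}(G)$. ∎

## 5. Applications

### 5.1. The finite basis property

**Theorem 5.1.** *Let $\mathfrak V$ be a variety that contains $G$ and satisfies all the laws $w_m$, for example $\operatorname{var}(G)$. For every $N\ge1$, the law $w_{N+2}$ is not a consequence of the laws of $\mathfrak V$ in at most $N$ variables. In particular, $\mathfrak V$ is not finitely based.*

*Proof.* The variety $\operatorname{var}(G)$ satisfies the hypotheses by Lemma 1.2.

Take $n=N+2$. By Proposition 4.2, every subgroup of $H_n$ on $N$ generators belongs to $\mathfrak V$. So $H_n$ satisfies all the laws of $\mathfrak V$ in at most $N$ variables, and therefore all their consequences. By Proposition 3.5, it does not satisfy $w_n$.

A finite set of laws involves only finitely many variables, so no such set defines $\mathfrak V$. ∎

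**Corollary 5.2.** *The groups $G$ and $G_{\mathbb R}$ are not finitely based. There is also a finitely generated torsion-free virtually nilpotent group that is not finitely based.*

*Proof.* For $G$ and $G_{\mathbb R}$, apply Lemma 1.2 and Theorem 5.1.

Write $Q=\{\pm1\}\times D$ as $\mathcal F/\mathcal R$, with $\mathcal F$ free of finite rank, and put $\mathcal B=\mathcal F/[\mathcal R,\mathcal R]$. This group is virtually abelian. It is torsion-free, as is every quotient of a free group by the derived subgroup of a normal subgroup [Hi55]. It satisfies each $w_m$, because the values of $\kappa$ lie in the abelian normal subgroup $\mathcal R/[\mathcal R,\mathcal R]$.

The fibre product $G^*=G\times_Q\mathcal B$ has finite index in $G\times\mathcal B$. So it is finitely generated and virtually nilpotent, and it satisfies the laws $w_m$.

An element of finite order in $G^*$ has trivial image in $\mathcal B$. It therefore lies in the kernel of $G\to Q$, which is torsion-free. Hence $G^*$ is torsion-free.

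Finally, $G^*$ maps onto $G$, so Theorem 5.1 applies to $\operatorname{var}(G^*)$. ∎

**Remark 5.3.** The elements $u_\gamma^2$ generate a normal subgroup of $H_n$, equal to $2C\times\{0\}$ in each factor $U_s$. The quotient is a finite $2$-group in which the $z_s$ remain independent, so Proposition 3.5 holds for it. Thus no finite set of laws of $G$ characterizes the members of $\operatorname{var}(G)$, even among finite $2$-groups.

Every finite quotient of $G$ is finitely based, by Theorem 1. The argument does not pass to such a quotient, because Lemma 2.3 divides by $2^n$ with $n$ unbounded.

### 5.2. Subvarieties

**Theorem 5.4.** *The variety $\operatorname{var}(\widehat G)$ has $2^{\aleph_0}$ subvarieties.*

*Proof.* For a set $\Sigma$ of integers $n\ge3$, let $\mathfrak V_\Sigma$ be the variety generated by the groups $H_n$ with $n\in\Sigma$. It is contained in $\operatorname{var}(\widehat G)$ by Proposition 4.1.

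By Proposition 3.5, $\mathfrak V_\Sigma$ satisfies $\widehat w_m$ if and only if $m\notin\Sigma$. Hence these varieties are pairwise distinct. There are no more than $2^{\aleph_0}$ varieties of groups, since each is determined by a subset of a countable free group. ∎
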